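\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\jap}{\langle\nabla\rangle}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GT}{\mathcal{G}_T}
\newcommand{\FT}{\mathcal{F}_T}
\newcommand{\GS}{\mathcal{G}_S}
\newcommand{\FS}{\mathcal{F}_S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title[Future-stability in Lovelock and Horndeski gravity]{The Nonlinear Future-Stability of de Sitter Solutions in Lovelock and Horndeski Gravity}
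\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider generally covariant Lagrangian theories of a metric and scalar fields whose field equations are of second order. In general these equations are fully nonlinear. We prove that a de Sitter solution is nonlinearly future-stable, without symmetry, if its linearization satisfies two finite-dimensional conditions: one on the principal symbol and one on the spatially homogeneous modes. The perturbed spacetimes are future causally geodesically complete, and their curvature converges exponentially. No coupling constant is assumed to be small. In Lovelock gravity, it follows that de Sitter space is stable if and only if its curvature is a simple root of the Lovelock polynomial. In shift-symmetric Horndeski gravity, the usual no-ghost and no-gradient-instability conditions imply the nonlinear stability of self-accelerating de Sitter solutions. The proof adapts the dissipative gauge and the energy currents that Speck used for the Euler-Einstein system.
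\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many extensions of general relativity have as their unknowns a Lorentzian metric $g$ on a manifold of dimension $1+n$, $n\geq3$, and scalar fields $\phi=(\phi^1,\dots,\phi^m)$, $m\geq0$. Their field equations
\begin{equation}\label{E:field}
E^{\mu\nu}(g,\phi)=0,\qquad E_A(g,\phi)=0\qquad(A=1,\dots,m)
\end{equation}
come from a covariant action and contain at most two derivatives of the unknowns. For $m=0$ these are the Lovelock theories \cite{Lo}, and for $n=3$, $m=1$ they are the Horndeski theories \cite{Ho}. When such a theory is used to model inflation or dark energy, the attractor is supposed to be a de Sitter solution
\begin{equation}\label{E:dS}
\bar g=-dt^2+e^{2Ht}\sum_{i=1}^n(dx^i)^2,\qquad \bar\phi=qt+\mathrm{const},\qquad H>0 .
\end{equation}
If $q\neq0$, the expansion can be driven by the kinetic terms of $\phi$ with no cosmological constant, and the solution is called \emph{self-accelerating}.

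The stability of \eqref{E:dS} is normally tested by linearizing the equations, or by restricting them to homogeneous fields. To our knowledge, stability under the full equations has remained open except for theories that reduce to the Einstein-scalar field system. It is not a formal consequence of those tests. The characteristic cones of \eqref{E:field} depend on the curvature, shocks are expected to form \cite{RTW}, and hyperbolicity can be lost during the evolution \cite{BLL}. We show that near \eqref{E:dS} the expansion prevents all of this. Precise versions of the following statements are in Sections \ref{S:Global} and \ref{S:Applications}.

\begin{quote}
\textbf{Main Results.} Suppose that the linearization at \eqref{E:dS} satisfies the conditions (H1) and (H2) of Section \ref{SS:Hyp}. Then \eqref{E:dS} is future-stable on $\mathbb T^n$. If $q=0$, global de Sitter space is future-stable on $\mathbb S^n$. On any closed manifold, data that are close to \eqref{E:dS} at a sufficiently large spatial scale launch a future-global solution. All of these solutions are future causally geodesically complete, and their curvature converges exponentially to that of de Sitter space. In particular:
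\begin{enumerate}
\item In every Lovelock theory, de Sitter space is future-stable if and only if $H^2$ is a simple root of the Lovelock polynomial.
\item In every shift-symmetric Horndeski theory, a self-accelerating de Sitter solution is future-stable if it satisfies the standard conditions $\GT,\FT,\GS,\FS>0$.
\item In Einstein-scalar-Gauss-Bonnet gravity, a de Sitter solution with constant $\phi$ is future-stable if the effective mass squared of $\phi$ is positive.
\end{enumerate}
\end{quote}

\begin{remark}
Statement (1) includes the de Sitter branch of Einstein-Gauss-Bonnet gravity found by Boulware and Deser \cite{BD}. That branch is often called unstable, because its effective Newton constant is negative and because of tunnelling between vacua \cite{BD,CP}. Our result concerns small classical perturbations in vacuum, and does not address matter or quantum effects.
\end{remark}

\begin{remark}
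We have not optimized the number of derivatives or the decay rate. We prove that our conditions are necessary only for Lovelock theories.
\end{remark}

\subsection{Comparison with previous work}
For the Einstein equations, the stability of de Sitter space is due to Friedrich \cite{Fr}, with an extension to all even spacetime dimensions by Anderson \cite{An}. Ringstr\"om \cite{Ri} treated scalar fields, in all dimensions and for arbitrary topology, using damped wave coordinates. Rodnianski and Speck \cite{RS} and Speck \cite{Sp} extended this method to perfect fluids. See \cite{Le} for a recent treatment of the vacuum case with full asymptotics. All of these works concern quasilinear equations that have energies given by differential expressions.

For \eqref{E:field}, Papallo and Reall \cite{PR} showed that wave coordinates generally fail to give a strongly hyperbolic system. Kov\'acs and Reall \cite{KR} solved the local problem at weak coupling with their modified harmonic gauge. Our gauge is a linear, damped version of theirs, and Lemma \ref{L:symmetrizer} follows their construction of a symmetrizer. We prove it here because self-accelerating solutions need not be weakly coupled. The linear stability conditions in (2) are those of Kobayashi, Yamaguchi and Yokoyama \cite{KYY}. For stability within the FLRW class, see \cite{KYY,MN} in case (2) and \cite{PSTV} in case (3). Undetermined metric functions at multiple roots of the Lovelock polynomial are known from Birkhoff-type classifications \cite{Wh,Ze}. Theorem \ref{T:Lovelock}(b) is a localized form of that phenomenon.

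\subsection{Comments on the analysis}
The proof in \cite{Sp} rests on three devices, and each has a counterpart here.

First, lower-order gauge terms turn the expansion into dissipation. We choose them so that, under (H2), every homogeneous mode of the gauge-fixed system decays, apart from constant changes of the spatial metric and shifts of $\phi$.

Second, top-order estimates come from an energy current that exists because the equations are variational, as in Christodoulou's framework \cite{Ch}. For \eqref{E:field} the canonical current degenerates along gauge directions. We use it at the level of symbols, and only on the physical polarizations, where (H1) makes it definite.

Third, the lower derivatives are controlled with better weights than the top ones. We need a strong form of this separation, because our energy does not detect the dissipation at all. The order-$N$ energy is only shown to grow at most like $e^{(A+1)t}$, but $A$ is \emph{independent of $N$}. At low order we treat the equations as ODEs. Each spatial derivative then comes with a factor $e^{-t}$, while by interpolation it costs only about $e^{At/N}$. Interpolation is used in a similar way near big bang singularities in \cite{FRS}. As a result, no information about intermediate frequencies is needed.

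\subsection{Outline of the paper}
Sections \ref{S:Notation}--\ref{S:Background} fix notation, the class of theories, and the hypotheses. Section \ref{S:Modified} introduces the modified system and splits it into principal and error terms. Section \ref{S:Energies} constructs the energies and proves local existence. Section \ref{S:Global} proves the stability theorem. Section \ref{S:Applications} proves (1)--(3) and constructs initial data.

\section{Notation}\label{S:Notation}

Greek indices run over $0,\dots,n$ and Latin indices over $1,\dots,n$. A dot denotes $\partial_t$, and $\bD$ is the Levi-Civita connection of $g$. We fix a closed Riemannian $n$-manifold $(\Sigma,\gamma)$, with connection $\nabla$ and connection Laplacian $\Delta=\tr\nabla^2$. For tensor fields on $\Sigma$ we set
\[
\jap=(1-\Delta)^{1/2},\qquad \|u\|_s=\|\jap^su\|_{L^2}.
\]
Constants may depend on the theory, the de Sitter solution and $\gamma$. In Section \ref{S:Energies}, dependence on the order $N$ is shown by writing $C_N$. We use the standard Sobolev and Moser inequalities \cite[Ch.~13]{Ta}. Multiplying $g$ by $H^2$ gives another theory of the same kind, so we take $H=1$ in all proofs.

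\section{The Field Equations}\label{S:Field}

\begin{definition}
A \emph{second-order theory} is given by a scalar Lagrangian $\mathcal L$ that is a smooth function of finitely many derivatives of $(g,\phi)$ and is natural under all local diffeomorphisms. We require that the expressions $E$ defined by
\[
\delta\int\mathcal L\,dV_g=\int(E^{\mu\nu}\delta g_{\mu\nu}+E_A\delta\phi^A)\,dV_g
\]
depend only on the $2$-jet of $(g,\phi)$.
\end{definition}

In a frame, variations of $(g,\phi)$ take values in $\cV=\mathrm{Sym}^2\mathbb R^{1+n}\oplus\mathbb R^m$, which we identify with its dual by the Euclidean product. Let $P(\xi):\cV\to\cV$ be the principal symbol of the linearization of $E$ at a given $2$-jet. It is obtained by substituting $\xi_\alpha\xi_\beta$ for $\partial_\alpha\partial_\beta$. The gauge directions are
\[
\sG(\xi)X=(\xi_\mu X_\nu+\xi_\nu X_\mu,\,0)\in\cV .
\]
The following facts are classical; see \cite{AD} for the last one.

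\begin{lemma}\label{L:structure}
For all fields, whether or not they solve \eqref{E:field}, we have
\begin{gather}
2\bD_\mu E^{\mu\nu}=E_A\bD^\nu\phi^A,\label{E:Noether}\\
P(\xi)^T=P(\xi),\qquad \sG(\xi)^TP(\xi)=0,\qquad P(\xi)\sG(\xi)=0.\label{E:Psym}
\end{gather}
In any coordinates, $E^{0\nu}$ is independent of $\partial_0^2(g,\phi)$, and $E$ is affine in $\partial_0^2(g,\phi)$.
\end{lemma}

\begin{proof}
Varying the action along a Lie derivative gives \eqref{E:Noether}. The third-order terms in \eqref{E:Noether} must vanish, which says that $\sG^TP=0$. Taking $\xi=dx^0$ gives the claim about $E^{0\nu}$.

The linearization of $\sqrt{|g|}E$ is a second variation, so it is formally self-adjoint. Write it as $p^{\alpha\beta}\partial_\alpha\partial_\beta+b^\alpha\partial_\alpha+c$ with $p^{\alpha\beta}=p^{\beta\alpha}$. Then each $p^{\alpha\beta}$ is symmetric, which completes \eqref{E:Psym}, and $b^0+(b^0)^T=2\partial_\beta p^{0\beta}$. The left side of this identity depends only on the $2$-jet. Hence the coefficient of $\partial_0^3(g,\phi)$ on the right vanishes, so $p^{00}$ is independent of $\partial_0^2(g,\phi)$.
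\end{proof}

\emph{Initial data} on $\Sigma$ consist of a Riemannian metric $\mathring g$, a symmetric tensor $\mathring K$, and maps $\mathring\phi,\mathring\pi:\Sigma\to\mathbb R^m$. They prescribe the two fundamental forms of a spacelike hypersurface with future unit normal $\hat N$, and the values of $\phi$ and $\hat N\phi$ on it. In Gaussian coordinates they determine the whole $2$-jet along $\Sigma$ except for the second normal derivatives. By Lemma \ref{L:structure}, the \emph{constraint equations} $\hat N_\mu E^{\mu\nu}=0$ are therefore conditions on the data alone.

\section{De Sitter Background Solutions}\label{S:Background}

We assume that \eqref{E:dS} solves \eqref{E:field} with $H=1$ and $\bar\phi=qt$. We fix a subspace $\mathcal T\subset\mathbb R^m$, possibly $\{0\}$, such that $E$ is invariant under translation of $\phi$ by elements of $\mathcal T$. We assume that $q\in\mathcal T$.

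\subsection{Reference geometries and unknowns}
Let $\bar g=-dt^2+a(t)^2\gamma$ and $\bar\phi=qt$, in one of two cases:
\begin{enumerate}
\item[(I)] $\gamma$ is arbitrary, $a=e^t$, and $t\geq0$;
\item[(II)] $q=0$, $\gamma$ is the unit round metric on $\mathbb S^n$, $a=\cosh t$, and $t\in\mathbb R$.
\end{enumerate}
Set $\tau=1/a\leq1$, $\omega=\dot a/a$ and $D=\tau\nabla$. In both cases $\dot\omega=1-\omega^2$. We use $\bar g$-orthonormal frames $(\partial_t,\tau e_i)$, where $(e_i)$ is $\gamma$-orthonormal. Taking components in these frames identifies spacetime tensors with $t$-dependent tensors on $(\Sigma,\gamma)$.

Let $I$ be the curvature tensor of constant curvature one. Then $\Riem(\bar g)=I+\rho$, where $\rho=\tau^2\Riem(\gamma)$ in case (I) and $\rho=0$ in case (II). The reference geometry is called \emph{exact} if $\rho=0$, and in that case it solves \eqref{E:field}.

We write
\[
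g=\bar g+\alpha\,dt^2+a(dt\otimes\beta+\beta\otimes dt)+a^2\chi,\qquad \phi=qt+\varphi .
\]
The unknown $w=(\alpha,\beta,\chi,\varphi)$ is a $t$-dependent section of a tensor bundle over $\Sigma$ with fibre $\cV$. Split $\varphi=\varphi_{\mathcal T}+\varphi_\perp$ along $\mathcal T\oplus\mathcal T^\perp$, and put
\[
y=(\chi,\varphi_{\mathcal T}),\qquad z=(\alpha,\beta,\varphi_\perp,\dot w),\qquad Z^\sharp=(Dw,D\dot w,D^2w),
\]
where $D^2w$ is the symmetrized Hessian. Finally, let $Z=(w,\dot w,Z^\sharp)=(y,z,Z^\sharp)$. We will show that $y$ converges and that $z$ decays.

By naturality, $E$ is a smooth function of $g$, $\Riem(g)$, $\phi$, $\bD\phi$ and $\bD^2\phi$. In our frames, $\bar\bD_0=\partial_t$, and $\bar\bD_i-D_i$ is $\omega$ times a constant matrix. Also $[\partial_t,D]=-\omega D$, and $E$ does not depend on the term $qt$ in the value of $\phi$. Hence \emph{the frame components of $E$ are smooth $O(n)$-equivariant functions of $(\omega,\rho,Z,\ddot w)$ alone}. Here $\omega=1$ in case (I), and we let $\omega$ range over $[-1,1]$ in case (II).

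Every small value of $(\rho,Z,\ddot w)$ is realized by some $2$-jet of fields, so Lemma \ref{L:structure} applies to it. The value $(\omega,0,0,0)$ represents the $2$-jet of \eqref{E:dS} in an orthonormal frame, whatever $\omega$ is. We denote the principal symbol there by $\bar P$, and we write $\xi=(\lambda,\theta)\in\mathbb R\times\mathbb R^n$.

\subsection{The two hypotheses}\label{SS:Hyp}
On the flat background \eqref{E:dS}, call a perturbation \emph{homogeneous} if it depends only on $t$. The Lie derivative of \eqref{E:dS} along $T(t)\partial_t+X^i(t)\partial_i$ is the homogeneous \emph{pure gauge} perturbation
\begin{equation}\label{E:puregauge}
\alpha=-2\dot T,\qquad\beta=e^t\dot X,\qquad\chi=2T\delta,\qquad\varphi=qT .
\end{equation}

\begin{itemize}
\item[\textbf{(H1)}] (a) $\ker\bar P(1,0)=\operatorname{im}\sG(1,0)$.

\noindent(b) For a unit vector $\theta$, there are distinct speeds $c_1,\dots,c_r>0$ and subspaces $\mathcal Y_j\subset\ker\bar P(c_j,\theta)$ such that $\sum_j\dim\mathcal Y_j=\dim\cV-2(n+1)$ and the quadratic form of $\partial_\lambda\bar P(c_j,\theta)$ is definite on $\mathcal Y_j$.
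\item[\textbf{(H2)}] Every homogeneous solution of the linearized equations is the sum of a perturbation \eqref{E:puregauge} and one for which $z(t)\to0$ as $t\to\infty$.
\end{itemize}
By $O(n)$-invariance, (H1b) then holds for all unit $\theta$, with the same speeds. We assume (H1) and (H2) throughout Sections \ref{S:Modified}--\ref{S:Global}.

\section{The Modified System}\label{S:Modified}

\subsection{The gauge}
Fix $\tilde c,\hat c>0$, different from each other and from all the $c_j$. Our gauge condition is $\Gamma(w)=0$, where
\begin{align*}
\Gamma_0(w)&=-\tfrac12(\dot\alpha+\tilde c^2\tr\dot\chi)+\tilde c^2D^i\beta_i-\tfrac12(1+n\tilde c^2)\alpha,\\
\Gamma_j(w)&=-\dot\beta_j+\tilde c^2D^i\chi_{ij}+\tfrac12D_j(\alpha-\tilde c^2\tr\chi)-\beta_j .
\end{align*}
The derivative terms are those of the linearized wave gauge for a metric with light speed $\tilde c$. For $Y=(Y_0,Y_j)$, define a symmetric tensor $B[Y]$ by its frame components:
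\begin{gather*}
B^{00}=-\dot Y_0+D^iY_i-Y_0,\qquad B^{0j}=-\dot Y_j+\hat c^2D_jY_0-Y_j,\\
B^{ij}=\hat c^2\big(D_iY_j+D_jY_i-\delta_{ij}(\dot Y_0+D^lY_l)\big).
\end{gather*}
The undifferentiated terms in $\Gamma$ and $B$ supply the dissipation. The \emph{modified system} is
\begin{equation}\label{E:modified}
E^{\mu\nu}+B^{\mu\nu}[\Gamma(w)]=0,\qquad E_A=0 .
\end{equation}
Let $\Gamma(\xi)$ and $B(\xi)$ be the principal symbols of $\Gamma$ and $B$. Put $\tilde p=\tilde c^2|\theta|^2-\lambda^2$ and $\hat p=\hat c^2|\theta|^2-\lambda^2$. Direct substitution gives
\begin{equation}\label{E:GammaG}
\Gamma(\xi)\sG(\xi)=\tilde p\,\mathrm{Id},\qquad \sG(\xi)^TB(\xi)=2\hat p\,\mathrm{Id}.
\end{equation}
The principal symbol of \eqref{E:modified} is $Q=P+B\Gamma$. By \eqref{E:Psym}, at every $2$-jet,
\begin{equation}\label{E:triangular}
\sG^TQ=2\hat p\,\Gamma,\qquad Q\sG=\tilde p\,B .
\end{equation}

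At the background, $Q(1,0)$ is invertible. Indeed, if $Q(1,0)v=0$, then $\Gamma v=0$ by \eqref{E:triangular}, and so $\bar Pv=0$. By (H1a), $v=\sG X$, and then $X=0$ by \eqref{E:GammaG}.

The system is affine in $\ddot w$, with coefficient $Q(1,0)$. Thus there is a ball $\mathcal U$ about $(\rho,Z)=0$ on which \eqref{E:modified} is equivalent to
\begin{equation}\label{E:F}
\ddot w=F(\omega,\rho,Z),\qquad F(\omega,0,0)=0,
\end{equation}
with $F$ smooth and $O(n)$-equivariant. Let $F_1(\theta)=\theta_j\,\partial F/\partial(D_j\dot w)$ and $F_2(\theta)=\theta_j\theta_l\,\partial F/\partial(D^2_{jl}w)$. Implicit differentiation gives, at the jet with $\ddot w=F$,
\begin{equation}\label{E:QF}
Q(\lambda,\theta)=Q(1,0)\big(\lambda^2-\lambda F_1(\theta)-F_2(\theta)\big).
\end{equation}

\subsection{Initial data and preservation of the gauge}
Given data $(\mathring g,\mathring K,\mathring\phi,\mathring\pi)$, we prescribe at $t=t_0$
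\begin{equation}\label{E:data}
\begin{gathered}
\alpha=0,\qquad\beta=0,\qquad\chi=\tau^2\mathring g-\gamma,\qquad\varphi=\mathring\phi-qt_0,\\
\dot\chi=2\tau^2(\mathring K-\omega\mathring g),\qquad\dot\varphi=\mathring\pi-q .
\end{gathered}
\end{equation}
The condition $\Gamma(w)|_{t_0}=0$ then determines $\dot\alpha$ and $\dot\beta$.

\begin{proposition}\label{P:gauge}
If the data satisfy the constraints, then a smooth solution of \eqref{E:modified} with these initial values satisfies $\Gamma(w)=0$. It therefore solves \eqref{E:field}.
\end{proposition}

\begin{proof}
Let $Y=\Gamma(w)$. By \eqref{E:Noether} and \eqref{E:modified}, $\bD_\mu B^{\mu\nu}[Y]=0$. By \eqref{E:GammaG}, this is a linear homogeneous system with scalar principal part $-\partial_t^2+\hat c^2\tau^2\Delta$. At $t_0$ we have $Y=0$ and $B^{0\nu}[Y]=-E^{0\nu}=0$, so that $\dot Y=0$. Uniqueness for linear wave equations gives $Y\equiv0$.
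\end{proof}

\subsection{Decomposition into principal and error terms}

\begin{proposition}\label{P:decomposition}
There is a constant $O(n)$-equivariant matrix $L$, all of whose eigenvalues have negative real part, such that solutions of \eqref{E:F} satisfy
\begin{equation}\label{E:zeq}
\dot z=Lz+\triangle_1+\triangle_2 .
\end{equation}
If $k>n/2$ is an integer, $t\geq0$, and $\|(\rho,Z)\|_k$ is sufficiently small, then
\begin{align}
\|\triangle_1\|_k&\leq C(\|y\|_k+\|z\|_k)\|z\|_k,\label{E:tri1}\\
\|\triangle_2\|_k&\leq C\|\rho\|_k+C\tau(\|w\|_{k+2}+\|\dot w\|_{k+2}).\label{E:tri2}
\end{align}
\end{proposition}

\begin{proof}
Let $F_0(y,z)$ be the value of $F$ at $\omega=1$, $\rho=0$, $Z^\sharp=0$. For constant $y$, the fields $-dt^2+e^{2t}(\delta+\chi)$ and $qt+\varphi_{\mathcal T}$ solve \eqref{E:field} and satisfy $\Gamma(w)=0$. Hence $F_0(y,0)=0$.

Since $\dot z=(\dot\alpha,\dot\beta,\dot\varphi_\perp,F)$, we obtain \eqref{E:zeq} with
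\[
Lz=(\dot\alpha,\dot\beta,\dot\varphi_\perp,\partial_zF_0(0,0)z).
\]
The only nonzero components of $\triangle_1$ and $\triangle_2$ are $F_0-\partial_zF_0(0,0)z$ and $F-F_0$, respectively. The first is a smooth multiple of $(y,z)\otimes z$. Since $F(\omega,0,0)=0$, the second is a combination of $\rho$, $(1-\omega)Z$ and $Z^\sharp$ with smooth coefficients. As $0\leq1-\omega\leq\tau^2$ for $t\geq0$, the Moser inequalities give \eqref{E:tri1} and \eqref{E:tri2}.

Now suppose that $Lz_0=\mu z_0$ with $\operatorname{Re}\mu\geq0$. Integrating for $y$, we get a complex homogeneous solution $w$ of the linearization of \eqref{E:modified} at \eqref{E:dS}, with $z=e^{\mu t}z_0$. For homogeneous $w$, the quantity $Y=\Gamma(w)$ is a linear function of $z$, so it is proportional to $e^{\mu t}$. The linearization of \eqref{E:Noether} gives $\bar\bD_\mu B^{\mu\nu}[Y]=0$. In components,
\[
\dot B^{00}+nB^{00}+\delta_{ij}B^{ij}=0,\qquad\dot B^{0j}+(n+1)B^{0j}=0,
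\]
that is,
\[
\ddot Y_0+(1+n+n\hat c^2)\dot Y_0+nY_0=0,\qquad(\partial_t+n+1)(\partial_t+1)Y_j=0 .
\]
All characteristic roots of these equations have negative real part, so $Y=0$. Thus $w$ solves the linearization of \eqref{E:field}.

By (H2), applied to real and imaginary parts, $w=w'+w''$, where $z(w')\to0$ and $w''$ has the form \eqref{E:puregauge}. Then $\Gamma(w'')=-\Gamma(w')\to0$. We compute
\[
\Gamma_0(w'')=\ddot T+\dot T,\qquad\Gamma_j(w'')=-(\dot\beta''_j+\beta''_j).
\]
Therefore $\dot T$, $\ddot T$, $\beta''$ and $\dot\beta''$ all tend to $0$. Because $q\in\mathcal T$, this means that $z(w'')\to0$. Hence $e^{\mu t}z_0\to0$, and $z_0=0$.
\end{proof}

\section{Norms and Energies}\label{S:Energies}

\subsection{The energy current}
For $|\theta|=1$, define a matrix on $\cV\oplus\cV$ by
\[
M=\begin{pmatrix}0&\mathrm{Id}\\F_2(\theta)&F_1(\theta)\end{pmatrix}.
\]
By \eqref{E:QF}, its eigenvectors are the pairs $(v,\lambda v)$ with $Q(\lambda,\theta)v=0$. Write $P(\lambda,\theta)=P_0+\lambda P_1+\lambda^2P_2$. The time component of the canonical current, at the level of symbols, is the symmetric matrix
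\[
J=\begin{pmatrix}P_1&P_2\\P_2&0\end{pmatrix}.
\]

\begin{lemma}\label{L:symmetrizer}
After $\mathcal U$ is shrunk, there is a smooth $O(n)$-equivariant family of positive definite symmetric matrices $S(\omega,\rho,Z,\theta)$ such that $SM$ is symmetric. The matrix $S(\omega,0,0,\theta)$ does not depend on $\omega$.
\end{lemma}

\begin{proof}
\emph{Step 1: the spectrum at the background.} For $\xi\neq0$, the map $\sG(\xi)$ is injective. By \eqref{E:triangular}, $Q\sG=0$ at $\lambda=\pm\tilde c$, and $\sG^TQ=0$ at $\lambda=\pm\hat c$. So at \emph{every} jet, each of these four numbers is an eigenvalue of $M$ of geometric multiplicity at least $n+1$.

Now work at the background, with $\lambda=c_j$. Differentiating $\bar P\sG=0$ shows that $\langle\partial_\lambda\bar P\,\sG X,v\rangle=0$ for all $v\in\ker\bar P$. For $v\in\mathcal Y_j$, let $v'=v-\tilde p^{-1}\sG\Gamma v$. Then $\Gamma v'=0$ and $\bar Pv'=0$, so $Qv'=0$. Moreover,
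\[
\big\langle J(v',\lambda v'),(v',\lambda v')\big\rangle=\langle\partial_\lambda\bar P\,v',v'\rangle=\langle\partial_\lambda\bar P\,v,v\rangle .
\]
By (H1b), $v\mapsto v'$ is therefore injective. We obtain a space of eigenvectors of dimension $\dim\mathcal Y_j$ on which $J$ is definite. The same holds at $\lambda=-c_j$, because $\bar P(-c_j,\theta)=\bar P(c_j,-\theta)$.

These dimensions add up to at least $4(n+1)+2\sum\dim\mathcal Y_j=2\dim\cV$. Hence we have found complete eigenspaces, and they span $\cV\oplus\cV$.

\emph{Step 2: nearby jets.} Surround the background eigenvalues by small disjoint discs. For small $(\rho,Z)$, the Riesz projectors $\Pi$ of these discs are smooth, real and of constant rank. The projectors at $\pm\tilde c$ and $\pm\hat c$ have rank $n+1$, so by Step 1, $M$ is a real scalar on their ranges.

Let $\Pi$ be the projector at one of the $\pm c_j$, and let $U$ lie in its range. Write $e^{sM}U=(u(s),u'(s))$, so that $Q(\partial_s,\theta)u=0$. The polynomial identity \eqref{E:triangular} gives $\hat p(\partial_s,\theta)\Gamma(\partial_s,\theta)u=0$. The function $\Gamma(\partial_s,\theta)u$ is an exponential polynomial whose exponents lie in a disc where $\hat p\neq0$. Hence it vanishes, and consequently $P_0u+P_1u'+P_2u''=0$. At $s=0$ this gives $JMU=(-P_0u,P_2u')$. Thus, for $U=(u,u')$ and $\tilde U=(\tilde u,\tilde u')$ in the range of $\Pi$,
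\[
\langle JMU,\tilde U\rangle=-\langle P_0u,\tilde u\rangle+\langle P_2u',\tilde u'\rangle,
\]
which is symmetric by \eqref{E:Psym}. By continuity, $J$ remains definite on the range of $\Pi$. We may therefore take
\[
S=\sum_{\pm\tilde c,\,\pm\hat c}\Pi^T\Pi+\sum_{\pm c_j}\sigma\,\Pi^TJ\Pi,
\]
where each sign $\sigma=\pm1$ makes its term nonnegative. This construction is equivariant and depends only on $P$ and $Q$.
\end{proof}

\subsection{The energy inequality}
We use two standard facts about pseudodifferential operators on $\Sigma$. First, $\jap$ is a classical operator of order one with principal symbol $|\theta|$ \cite{Se}. Second, operators of order zero are bounded on $L^2$, and products and adjoints obey the principal symbol calculus, with bounds that involve only finitely many derivatives of the symbols \cite[\S18.1]{Hor}.

Fix a quantization $\mathrm{Op}$ of symbols of degree zero, using an atlas and a partition of unity. Choose a fixed self-adjoint operator $\cS_0\geq c>0$ with principal symbol $S(\omega,0,0,\theta)$. One exists by G\aa rding's inequality, after adding a multiple of $\jap^{-1}$. Put
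\[
\cS=\cS_0+\operatorname{Re}\mathrm{Op}\big(S(\omega,\rho,Z,\cdot)-S(\omega,0,0,\cdot)\big).
\]
Choose $k_0\geq3$ so that the finitely many calculus bounds used below involve at most $k_0-2$ spatial derivatives of $(\rho,Z)$. Let
\[
\eta(t)=\|(\rho,Z)(t)\|_{C^{k_0}} .
\]
Fix $\eta_0\in(0,1)$ so small that $\eta\leq\eta_0$ keeps $(\rho,Z)$ in a compact subset of $\mathcal U$ and implies $C^{-1}\leq\cS\leq C$. For a pair of sections $(W_0,W_1)$, define
\[
U=(i\tau\jap W_0,\,W_1),\qquad\cE[W_0,W_1]^2=\langle\cS U,U\rangle_{L^2}+\|W_0\|_0^2 .
\]

In order to obtain local existence as well, we treat the regularized system
\begin{equation}\label{E:viscous}
\dot w=v+\nu\Delta w,\qquad\dot v=F(\omega,\rho,Z)+\nu\Delta v,\qquad0\leq\nu\leq1,
\end{equation}
where now $Z=Z[w,v]=(w,v,Dw,Dv,D^2w)$. For even $N\geq2$, let $\cE_N=\cE[\jap^Nw,\jap^Nv]$. Then
\begin{equation}\label{E:equiv}
\cE_N\approx\|w\|_N+\tau\|w\|_{N+1}+\|v\|_N .
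\end{equation}

\begin{proposition}\label{P:energy}
There is a constant $A$, independent of $N$ and $\nu$, with the following properties. Let $(w,v)$ be a smooth solution of \eqref{E:viscous} with $\eta\leq\eta_0$.

\emph{(a)} If $\dot W_0=W_1+\nu\Delta W_0$ and $\dot W_1=\partial_ZF\cdot Z[W_0,W_1]+\nu\Delta W_1+R$, where $\partial_ZF$ is evaluated along $(w,v)$, then
\[
\tfrac{d}{dt}\cE^2\leq2A\cE^2+C\|R\|_0\,\cE .
\]

\emph{(b)} For every even $N\geq2$,
\begin{equation}\label{E:energy}
\tfrac{d}{dt}\cE_N^2\leq2\big(A+C_N(\eta+\tau)\big)\cE_N^2+C_N\|\rho\|_N\,\cE_N .
\end{equation}
\end{proposition}

\begin{proof}
(a) We have $\dot U=\tau\mathcal MU+\nu\Delta U+f$, where $\|f\|_0\leq C\cE+\|R\|_0$ and
\[
\mathcal M=\begin{pmatrix}0&i\jap\\-iF_2(\nabla)\jap^{-1}&F_1(\nabla)\end{pmatrix}.
\]
The principal symbol of $\mathcal M$ is $i|\theta|M(\theta/|\theta|)$. By Lemma \ref{L:symmetrizer}, the order-one symbol of $\cS\mathcal M+\mathcal M^*\cS$ vanishes. So this operator has norm at most $C$ on $L^2$.

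The commutator $[\jap,\cS]$ also has norm at most $C$. Since $\Delta=1-\jap^2$, it follows that
\[
\operatorname{Re}\langle\cS U,\Delta U\rangle\leq C\|U\|_0^2-C^{-1}\|U\|_1^2+C\|U\|_0\|U\|_1\leq C\|U\|_0^2 .
\]
The equations \eqref{E:viscous} give $\|\partial_t(\rho,Z)\|_{C^{k_0-2}}\leq C\eta$, and $|\dot\omega|\leq1$. Hence $\|\dot\cS\|\leq C$. Finally, $\frac{d}{dt}\|W_0\|_0^2\leq2\|W_0\|_0\|W_1\|_0$. Adding these bounds proves (a).

(b) Apply $\jap^N=(1-\Delta)^{N/2}$ to \eqref{E:viscous}. Then $(W_0,W_1)=\jap^N(w,v)$ satisfies the system in (a). Since $F$ is equivariant, the chain rule holds for covariant derivatives with no further terms. With $\zeta=(\rho,Z)$, the remainder $R$ consists of terms of four kinds:
\begin{itemize}
\item $F-\partial_ZF\cdot Z$, which is $O(|\rho|+|Z|^2)$.
\item $\partial_\rho F\cdot\Delta^l\rho$ with $2l\leq N$.
\item Bounded multiples of $\nabla^{l_1}\zeta\otimes\dots\otimes\nabla^{l_j}\zeta$, with $j\geq2$, all $l_i\geq1$, and $\sum l_i\leq N$. By Moser's inequality for $\nabla\zeta$, their $L^2$ norms are at most $C_N\eta\|\zeta\|_{N-1}$.
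\item $\partial_ZF\cdot\big(\jap^NZ[w,v]-Z[W_0,W_1]\big)$. This involves the commutators of $\jap^N$ with $D$ and $D^2$. Its norm is at most $C_N\tau(\|w\|_N+\|v\|_N+\tau\|w\|_{N+1})$.
\end{itemize}
Since $\|Z\|_{N-1}\leq C_N\cE_N$, we get $\|R\|_0\leq C_N\big((\eta+\tau)\cE_N+\|\rho\|_N\big)$. Now apply (a).
\end{proof}

\subsection{Local existence and the continuation principle}

\begin{proposition}\label{P:local}
Smooth values of $(w,\dot w)$ at $t_0$ with $\eta(t_0)<\eta_0$ launch a smooth solution of \eqref{E:modified} with $\eta<\eta_0$, on a maximal interval $[t_0,T_{\max})$. If $T_{\max}<\infty$, then $\limsup_{t\uparrow T_{\max}}\eta=\eta_0$. Any smooth solution with the same initial values agrees with this one on their common interval of existence.
\end{proposition}

\begin{proof}
For large $s$, the map $(w,v)\mapsto F$ is locally Lipschitz from an open subset of $H^{s+1}\times H^s$ to $H^{s-1}$. The heat semigroup gains one derivative at the integrable cost $t^{-1/2}$. So for $\nu>0$, Duhamel's formula gives a smooth solution of \eqref{E:viscous}. It persists as long as its Sobolev norms stay bounded and $\eta<\eta_0$.

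By \eqref{E:energy}, on bounded time intervals on which $\eta<\eta_0$, every Sobolev norm is bounded uniformly in $\nu$. In particular $\eta$ is Lipschitz in $t$, uniformly in $\nu$. Hence the solutions exist on a common interval. By the Arzel\`a-Ascoli theorem, a subsequence converges, as $\nu\to0$, to a smooth solution of \eqref{E:F}.

If $T_{\max}<\infty$, then \eqref{E:energy} with $\nu=0$ shows that the solution extends smoothly to $T_{\max}$. It can be continued unless $\eta(T_{\max})=\eta_0$.

For uniqueness it suffices to consider a short interval, on which both solutions satisfy \eqref{E:F}. Their difference $W$ solves the system of Proposition \ref{P:energy}(a), with $|R|\leq C|Z[W,\dot W]|^2$. Integration by parts gives $\|\nabla u\|_{L^4}^2\leq C\|u\|_0\|u\|_{C^2}$. Applying this to $u=(W,DW,\dot W)$, we get $\|R\|_0\leq C\cE[W,\dot W]$, with $C$ depending on the two solutions. Gronwall's inequality gives $W=0$.
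\end{proof}

\section{Global Existence and Future Causal Geodesic Completeness}\label{S:Global}

\subsection{The global existence theorem}

\begin{theorem}[\textbf{Global existence for the modified system}]\label{T:modified}
Assume \emph{(H1)} and \emph{(H2)}, and fix a reference geometry. There are integers $N>k>n/2+2$ and numbers $\delta>0$, $t_*\geq0$ with the following property. Suppose that $t_0\geq t_*$, or that the reference geometry is exact and $t_0$ is any time in its range. Then there are $\epsilon_0,C>0$ such that smooth initial values with
\[
\epsilon:=\|w(t_0)\|_{N+1}+\|\dot w(t_0)\|_N+\|\rho(t_0)\|_N\leq\epsilon_0
\]
launch a smooth solution of \eqref{E:modified} on $[t_0,\infty)\times\Sigma$. There is a limit $y_\infty$ with $\|y_\infty\|_k\leq C\epsilon$ such that
\begin{equation}\label{E:decay}
\|y-y_\infty\|_k+\|z\|_k+\|Z^\sharp\|_k+\|\ddot w\|_k\leq C\epsilon e^{-\delta(t-t_0)} .
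\end{equation}
For $t_0\geq t_*$, the constants $\epsilon_0$ and $C$ do not depend on $t_0$.
\end{theorem}

\begin{proof}
Let $X_l=\|w\|_l+\|\dot w\|_l$. Fix $k>k_0+2+n/2$, so that $\eta\leq C(X_k+\|\rho\|_k)$. Since $A$ is independent of $N$, we can fix an even $N>k+2$ such that
\begin{equation}\label{E:Nchoice}
\sigma:=\frac{2}{N-k}\quad\text{satisfies}\quad(A+1)\sigma\leq\frac12 .
\end{equation}
From now on, constants may depend on $N$. By Proposition \ref{P:decomposition}, there is $\delta\in(0,1/4]$ with $|e^{sL}|\leq Ce^{-2\delta s}$ for $s\geq0$. The same bound holds on $H^k$, because $L$ commutes with $\jap$.

First let $t_0\geq t_*$, and write $s=t-t_0$. Then $\tau(t)\leq2\tau(t_0)e^{-s}$ and $\|\rho(t)\|_N\leq\epsilon e^{-2s}$. We may assume that $\epsilon>0$. We make the bootstrap assumption
\begin{equation}\label{E:boot}
X_k(t)\leq C_*\epsilon .
\end{equation}
We will choose $C_*\geq2$ first, then $t_*$, and then $\epsilon_0$. The constants $C$ below do not depend on these choices.

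\emph{Top order.} Take $t_*$ large and $\epsilon_0$ small, so that $C_N(\eta+\tau)\leq1$, $\eta\leq\eta_0/2$ and $C_*\tau(t_0)\leq1$. Then \eqref{E:equiv} and \eqref{E:energy} give
\[
X_N\leq C\epsilon e^{(A+1)s}.
\]

\emph{Interpolation.} By \eqref{E:Nchoice} and \eqref{E:boot},
\[
X_{k+2}\leq CX_k^{1-\sigma}X_N^{\sigma}\leq CC_*\epsilon e^{s/2}.
\]
Since $C_*\tau(t_0)\leq1$, it follows that
\begin{equation}\label{E:sharp}
\|Z^\sharp\|_k\leq C\tau X_{k+2}\leq C\epsilon e^{-s/2}.
\end{equation}

\emph{Low order.} The norm $\|(\rho,Z)\|_k$ is now small. So \eqref{E:tri1} and \eqref{E:tri2} give $\|\triangle_1\|_k\leq CC_*\epsilon\|z\|_k$ and $\|\triangle_2\|_k\leq C\epsilon e^{-s/2}$. Let $\mathfrak m(t)$ be the supremum of $e^{\delta s}\|z\|_k$ over $[t_0,t]$. Duhamel's formula for \eqref{E:zeq} yields
\[
\mathfrak m\leq C\epsilon+CC_*\epsilon\,\mathfrak m .
\]
For $\epsilon_0$ small we conclude that $\|z\|_k\leq C\epsilon e^{-\delta s}$. Since $\dot y$ is a component of $z$, integration gives $\|y\|_k\leq C\epsilon$. Thus $X_k\leq C_1\epsilon$, with $C_1\geq1$ independent of $C_*$.

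The choice $C_*=2C_1$ strictly improves \eqref{E:boot}, and Proposition \ref{P:local} gives $T_{\max}=\infty$. The limit $y_\infty$ exists because $\|\dot y\|_k$ decays exponentially. The remaining bounds in \eqref{E:decay} follow from \eqref{E:sharp} and \eqref{E:zeq}.

Finally, suppose that $\rho=0$ and $t_0<t_*$. On $[t_0,t_*]$, \eqref{E:energy} gives $\cE_N\leq C\epsilon$ as long as $\eta<\eta_0$, and $\eta\leq C\cE_N$. For small $\epsilon$, the solution therefore reaches $t_*$ with $\|w\|_{N+1}+\|\dot w\|_N\leq C\epsilon$. The first case then applies.
\end{proof}

\subsection{The stability theorem}

\begin{theorem}[\textbf{Future-stability of de Sitter solutions}]\label{T:main}
Assume \emph{(H1)} and \emph{(H2)}, and let $N,k,\delta,t_0$ be as in Theorem \ref{T:modified}. Let $(\mathring g,\mathring K,\mathring\phi,\mathring\pi)$ be smooth data satisfying the constraints. Suppose that
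\[
\epsilon:=\|\tau^2\mathring g-\gamma\|_{N+1}+\|\tau^2(\mathring K-\omega\mathring g)\|_N+\|\mathring\phi-qt_0\|_{N+1}+\|\mathring\pi-q\|_N+\|\rho\|_N,
\]
evaluated at $t_0$, is sufficiently small. Then the data launch a smooth solution of \eqref{E:field} on $[t_0,\infty)\times\Sigma$ with the following properties.
\begin{enumerate}
\item The estimate \eqref{E:decay} holds. In particular, the induced metrics, multiplied by $\tau^2$, converge exponentially to $\gamma+\chi_\infty$. In frame components,
\[
|\Riem(g)-I|\leq C\epsilon e^{-\delta(t-t_0)} .
\]
\item The metric $g$ is future causally geodesically complete.
\item If another smooth solution induces on a hypersurface the same data that $(g,\phi)$ induces on $\{t=t_1\}$, for some $t_1\geq t_0$, then the two solutions agree up to a diffeomorphism for a short time to the future.
\end{enumerate}
\end{theorem}

\begin{proof}
Existence and \eqref{E:decay} follow from \eqref{E:data}, Theorem \ref{T:modified} and Proposition \ref{P:gauge}.

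(1) The components of $\Riem(g)-I$ are smooth functions of $(\omega,\rho,Z,\ddot w)$. They vanish when $(\rho,Z,\ddot w)=0$. They also vanish when $\omega=1$ and $(\rho,z,Z^\sharp,\ddot w)=0$, since that is a jet of $-dt^2+e^{2t}(\delta+\chi)$ with constant $\chi$. So they are bounded by
\[
C\big(|\rho|+(1-\omega)|Z|+|z|+|Z^\sharp|+|\ddot w|\big),
\]
and \eqref{E:decay} applies.

(2) For $-dt^2+e^{2t}(\delta+\chi)$ with constant $\chi$, the tensor $\bD^2t+g+dt^2$ vanishes. As in (1), its frame components for our solution tend to $0$ uniformly as $t\to\infty$.

Let $x(s)$ be a future-inextendible causal geodesic, affinely parametrized with $g(x',x')\in\{0,-1\}$, and let $u=dt/ds>0$. Since $w$ is uniformly small, the frame components of $x'$ are $O(u)$. In particular $t\to\infty$ along the curve, since otherwise it would have an endpoint. For large $t$,
\[
u'=\bD^2t(x',x')=-g(x',x')-u^2+o(1)u^2\leq1-\tfrac12u^2 .
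\]
So $u$ is bounded, and $s\to\infty$.

(3) Let $(g',\phi')$ be the other solution. We seek a map $\psi$ with $\Gamma(\psi^*g'-\bar g)=0$. Let $\tilde g^{\mu\nu}$ be the coordinate components of $-\partial_t^2+\tilde c^2\tau^2\gamma^{-1}$. In coordinates, the condition reads
\[
g'_{ab}\,\partial_\nu\psi^a\;\tilde g^{\kappa\lambda}\partial_\kappa\partial_\lambda\psi^b=f_\nu(t,x,\psi,\partial\psi),
\]
with $f$ smooth. As long as $d\psi$ is invertible, this is a semilinear wave system.

Solve it for a short time, taking $\psi|_{t_1}$ to be the given identification of hypersurfaces. Choose $\partial_t\psi|_{t_1}$ so that $\psi^*g'$ has the same lapse and shift as $g$. Then $\psi^*(g',\phi')$ and $(g,\phi)$ have the same values of $w$, $\dot\chi$ and $\dot\varphi$ at $t_1$. By the gauge condition, they also have the same $\dot\alpha$ and $\dot\beta$. Both solve \eqref{E:modified}, so they agree by Proposition \ref{P:local}.
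\end{proof}

We call a de Sitter solution \emph{future-stable} if the conclusions of Theorem \ref{T:main} hold for it.

\section{Applications}\label{S:Applications}

\begin{lemma}\label{L:Einstein}
Conditions \emph{(H1)} and \emph{(H2)} hold for the Einstein equations with $\Lambda=n(n-1)/2$. They also hold, with $q=0$ and $\mathcal T=\{0\}$, if a minimally coupled scalar field of positive mass is added.
\end{lemma}

\begin{proof}
On the metric components, the form of $\bar P(1,0)$ is a nonzero multiple of $|\chi|^2-(\tr\chi)^2$, which is nondegenerate in $\chi$. The scalar field adds a nonzero multiple of $\varphi^2$. This proves (H1a).

For (H1b), take the single speed $1$. Let $\mathcal Y$ consist of the trace-free $\chi$ with $\theta^i\chi_{ij}=0$, together with $\varphi$. Its dimension is $(n+1)(n-2)/2+m=\dim\cV-2(n+1)$. On $\mathcal Y$, the operator $\bar P(\lambda,\theta)$ is $\lambda^2-1$ times a definite matrix, since the two kinetic terms have the same sign.

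For (H2), use \eqref{E:puregauge} to make $\alpha=\beta=0$. The linearized equations then give $\tr\dot\chi=0$, $\ddot\chi+n\dot\chi=0$, and $\ddot\varphi+n\dot\varphi+M^2\varphi=0$, where $M>0$ is the mass. Hence $z\to0$.
\end{proof}

\subsection{Lovelock gravity}
For a curvature tensor $R$ and $0\leq p\leq n/2$, put
\[
T_p(R)^\mu_\nu=\frac{(n-2p)!}{2^p\,n!}\,\delta^{\mu\mu_1\cdots\mu_{2p}}_{\nu\nu_1\cdots\nu_{2p}}\,R^{\nu_1\nu_2}{}_{\mu_1\mu_2}\cdots R^{\nu_{2p-1}\nu_{2p}}{}_{\mu_{2p-1}\mu_{2p}} .
\]
The Lovelock equations are $\sum_pa_pT_p(\Riem(g))=0$, with constants $a_p$. They form a second-order theory \cite{Lo}. The \emph{Lovelock polynomial} is $\mathcal P(x)=\sum_pa_px^p$.

With our normalization, replacing one factor $R$ by $I$ turns $T_p$ into $T_{p-1}$. Writing $\Riem(g)=H^2I+\mathbb F$, the equations therefore become
\begin{equation}\label{E:Lovelock}
\sum_j\frac{\mathcal P^{(j)}(H^2)}{j!}\,T_j(\mathbb F)=0 .
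\end{equation}
In particular, de Sitter space is a solution exactly when $\mathcal P(H^2)=0$.

\begin{theorem}\label{T:Lovelock}
Let $H^2>0$ be a root of $\mathcal P$.

\emph{(a)} If $\mathcal P'(H^2)\neq0$, then de Sitter space is future-stable.

\emph{(b)} If $\mathcal P'(H^2)=0$, then it is not. In fact, given a point $o$ of de Sitter space and a neighborhood of $o$, there is a smooth solution on the complement of $o$ that equals de Sitter space outside the neighborhood. Its scalar curvature blows up along a future-directed timelike geodesic in finite proper time.
\end{theorem}

\begin{proof}
(a) The tensor $T_1(\mathbb F)$ is $-2/(n(n-1))$ times the Einstein tensor of $g$ plus $\frac{n(n-1)}{2}H^2g$. The terms with $j\geq2$ in \eqref{E:Lovelock} are at least quadratic in $\mathbb F$. So the linearized operator is a nonzero multiple of the one in Lemma \ref{L:Einstein}, and Theorem \ref{T:main} applies.

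(b) Use coordinates \eqref{E:dS} centered at $o$, with $H=1$. For any function $f(t,x)>0$, consider
\[
g=g_0+f^2(dx^n)^2,\qquad g_0=-dt^2+e^{2t}\sum_{i<n}(dx^i)^2 .
\]
The hypersurfaces $x^n=\mathrm{const}$ are totally geodesic and have constant curvature one. By the Gauss and Codazzi equations, a component of $\mathbb F$ vanishes unless both of its index pairs contain $n$. By antisymmetry, $T_j(\mathbb F)=0$ for $j\geq2$. Thus $g$ solves \eqref{E:Lovelock} for every $f$.

Take $f=e^t+\vartheta\,(t^2+|x|^2)^{3/4}$, where $\vartheta\geq0$ is a cutoff that is supported in the neighborhood and equals one near $o$. The line $x=0$, $t<0$ is a unit-speed geodesic. We have $\scal(g)=n(n-1)-2f^{-1}\Box_{g_0}f$, and along this line
\[
\Box_{g_0}f=\big(\tfrac32(n-1)-\tfrac34\big)|t|^{-1/2}+O(1)\qquad\text{as }t\uparrow0 .
\]
If $o$ is placed to the future of the initial slice, we obtain an incomplete solution with exactly de Sitter data. Smooth choices of $f$ show that uniqueness fails as well.
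\end{proof}

For example, $\mathcal P(x)=x+a_2x^2$ with $a_2<0$ has the simple root $-1/a_2$. This is the Boulware-Deser branch.

\subsection{Self-accelerating solutions in Horndeski gravity}
Let $n=3$ and $X=-\frac12\bD_\mu\phi\bD^\mu\phi$. Let $G_2,\dots,G_5$ be smooth functions of $X$, and let $\mathrm{Ein}$ be the Einstein tensor. The shift-symmetric Horndeski Lagrangian is
\begin{multline*}
\mathcal L=G_2-G_3\Box\phi+G_4\scal+G_4'\big[(\Box\phi)^2-\tr(\bD^2\phi)^2\big]+G_5\,\mathrm{Ein}^{\mu\nu}\bD_\mu\bD_\nu\phi\\
-\tfrac16G_5'\big[(\Box\phi)^3-3\Box\phi\,\tr(\bD^2\phi)^2+2\tr(\bD^2\phi)^3\big].
\end{multline*}
Suppose that \eqref{E:dS} is a solution with $q\neq0$, and take $\mathcal T=\mathbb R$.

We quote the second variation from \cite[(4.3), (4.24)]{KYY}. There are constants $\GT,\FT,\Xi,\Theta$, given in \cite[(4.4), (4.5), (4.25), (4.26)]{KYY}, where $\Xi$ is called $\Sigma$, for which the following holds. For transverse trace-free $\chi$, the quadratic action is
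\begin{equation}\label{E:ST}
\frac18\int a^3\big(\GT|\dot\chi|^2-\FT|D\chi|^2\big)\,dt\,dx .
\end{equation}
For $\alpha=-2\mathsf n$, $\beta=D\mathsf b$, $\chi=2\zeta\delta$, $\varphi=0$, and with $\Delta_a=D^iD_i$, it is
\begin{multline}\label{E:SS}
\int a^3\Big(-3\GT\dot\zeta^2+\FT|D\zeta|^2+\Xi\mathsf n^2-2\Theta\mathsf n\Delta_a\mathsf b\\
+2\GT\dot\zeta\Delta_a\mathsf b+6\Theta\mathsf n\dot\zeta-2\GT\mathsf n\Delta_a\zeta\Big)\,dt\,dx .
\end{multline}
When $\Theta\neq0$, one defines
\[
\GS=\frac{\Xi\GT^2}{\Theta^2}+3\GT,\qquad\FS=\frac{H\GT^2}{\Theta}-\FT .
\]

\begin{theorem}\label{T:Horndeski}
If $\Theta\neq0$ and $\GT,\FT,\GS,\FS>0$, then the solution \eqref{E:dS} is future-stable. More generally, this holds if $\Theta\neq0$, both $c_T^2=\FT/\GT$ and $c_S^2=\FS/\GS$ are positive, and either $\GT\GS>0$ or $c_T\neq c_S$.
\end{theorem}

\begin{proof}
Take $H=1$ and put $r=\Theta/\GT\neq0$.

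\emph{The symbol on scalar perturbations.} Consider
\begin{equation}\label{E:Newton}
\alpha=-2\Phi,\qquad\beta=0,\qquad\chi=2\Psi\delta,\qquad\varphi=qT,
\end{equation}
with compactly supported functions $\Phi,\Psi,T$. The second variation is unchanged if we subtract the Lie derivative of the background along $T\partial_t$. Doing so gives the perturbation in \eqref{E:SS} with $\mathsf n=\Phi-\dot T$, $\mathsf b=T$ and $\zeta=\Psi-T$. The terms with three derivatives reduce by integration by parts:
\[
\int a^3\big(2\Theta\dot T\Delta_aT+2\GT\dot\zeta\Delta_aT+2\GT\dot T\Delta_a\zeta\big)=\int a^3\big(\Theta|DT|^2+2\GT D\zeta\cdot DT\big).
\]
The part of the Lagrangian with two derivatives is then
\begin{multline*}
-3\GT\dot\zeta^2-6\Theta\dot T\dot\zeta+\Xi\dot T^2+\FT|D\zeta|^2\\
+2\GT D\zeta\cdot DT+\Theta|DT|^2+2D\Phi\cdot D(\GT\zeta+\Theta T).
\end{multline*}
Set $u=\zeta+rT$ and $\Phi'=\Phi+(1-r\FT/\GT)T$. Note that $r^2\GS=\Xi+3\Theta^2/\GT$ and $r^2\FS=\Theta-r^2\FT$. Up to one common factor, the form of $\bar P(\lambda,\theta)$ is therefore
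\begin{equation}\label{E:scalarform}
(\FT|\theta|^2-3\GT\lambda^2)u^2+2\GT|\theta|^2\Phi'u+r^2(\GS\lambda^2-\FS|\theta|^2)T^2
\end{equation}
on the amplitudes \eqref{E:Newton}, and
\begin{equation}\label{E:tensorform}
\tfrac18(\GT\lambda^2-\FT|\theta|^2)|\chi|^2
\end{equation}
on transverse trace-free $\chi$.

\emph{Proof of (H1a).} Let $\theta\to0$ in these formulas and use $O(3)$-invariance. The form of $\bar P(1,0)$ is $\frac18\GT|\chi^\circ|^2-3\GT u^2+r^2\GS T^2$, where $\chi^\circ$ is the trace-free part of $\chi$. This is nondegenerate in $(\chi,\varphi)$, as required.

\emph{Proof of (H1b).} Let $|\theta|=1$. The symbol commutes with the stabilizer $O(2)$ of $\theta$. The transverse trace-free tensors form a two-dimensional isotypic component of $\cV$. By \eqref{E:tensorform}, they lie in $\ker\bar P(c_T,\theta)$.

The $O(2)$-invariant vectors form a five-dimensional space, spanned by the amplitudes \eqref{E:Newton} and two gauge directions. Let $v$ be the amplitude with $u=\Phi'=0$ and $T=1$. By \eqref{E:scalarform} and \eqref{E:Psym}, the invariant vector $\bar P(c_S,\theta)v$ is orthogonal to this whole space. So it vanishes.

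On these two subspaces, the form of $\partial_\lambda\bar P$ is the common factor times $\frac14c_T\GT|\chi|^2$ and $2c_Sr^2\GS T^2$, respectively. The two subspaces are orthogonal for this form. If $c_T=c_S$, we take their sum, on which the form is definite because $\GT\GS>0$. The total dimension is $3=11-8$.

\emph{Proof of (H2).} Since $q\neq0$, we can use \eqref{E:puregauge} to make $\varphi=0$ and $\beta=0$. The linearized operator is polynomial in the spatial frequency, so \eqref{E:ST} and \eqref{E:SS} also determine it at frequency zero. We obtain
\[
\partial_t(a^3\dot\chi^\circ)=0,\qquad\Xi\mathsf n+3\Theta\dot\zeta=0,\qquad\partial_t\big(a^3(\Theta\mathsf n-\GT\dot\zeta)\big)=0 .
\]
Since $\Xi\GT+3\Theta^2=r^2\GT\GS\neq0$, each of $\mathsf n$, $\dot\zeta$ and $\dot\chi^\circ$ is a constant multiple of $e^{-3t}$. Hence $z\to0$, and Theorem \ref{T:main} applies.
\end{proof}

\begin{remark}
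The Lagrangian $\frac12\scal-X+\frac12X^2-\frac{\sqrt2}{3}X\Box\phi$ has a de Sitter solution with $q=1$ and $H^2=1/8$, by \cite[(3.17), (3.18)]{KYY}. There $\GT=\FT=1$, $\Theta=H/3$, $\Xi=7/8$, $\GS=66$ and $\FS=2$. So the theorem applies, with $c_S^2=1/33$. This solution is far from weak coupling, and the theory has no cosmological constant.
\end{remark}

\subsection{Einstein-scalar-Gauss-Bonnet gravity}
Let $n=3$ and let $\mathcal L_{GB}$ be the Gauss-Bonnet scalar. The Lagrangian
\[
\mathcal L=\tfrac12\scal+X-V(\phi)+f(\phi)\mathcal L_{GB}
\]
defines a second-order theory \cite[Appendix A]{KYY}.

\begin{theorem}\label{T:EsGB}
Suppose that at $\phi=\phi_0$ we have
\[
V=3H^2>0,\qquad V'=24H^4f',\qquad V''-24H^4f''-384H^6(f')^2>0 .
\]
Then de Sitter space with $\phi\equiv\phi_0$ is future-stable.
\end{theorem}

\begin{proof}
We have $\mathcal L_{GB}=|\mathrm{Weyl}|^2-2|\mathrm{Ric}^\circ|^2+\frac16\scal^2$, where $\mathrm{Ric}^\circ$ is the trace-free Ricci tensor. So $\mathcal L_{GB}-4H^2\scal+24H^4$ vanishes to second order at de Sitter space. The term $f(\phi_0)\mathcal L_{GB}$ has zero variation. Hence the first and second variations agree with those of $\frac12\Omega\scal+X-\tilde V$, where
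\[
\Omega=1+8H^2\big(f-f(\phi_0)\big),\qquad\tilde V=V+24H^4\big(f-f(\phi_0)\big).
\]
In terms of the metric $\Omega g$, this is Einstein gravity with a minimally coupled scalar field. Its kinetic coefficient is $\Omega^{-1}+\frac32(\Omega'/\Omega)^2>0$, and its potential is $\tilde V/\Omega^2$. At $\phi_0$, this potential and its first two derivatives equal
\[
V,\qquad V'-24H^4f',\qquad V''-24H^4f''-384H^6(f')^2 .
\]
So Lemma \ref{L:Einstein} applies in the new variables. At the linear level, the change of variables adds $\Omega'(\phi_0)\varphi\,\bar g$ to the metric perturbation. This preserves (H1) and (H2).
\end{proof}

\subsection{Existence of data}
The following proposition shows that the topology of $\Sigma$ is unrestricted.

\begin{proposition}\label{P:data}
In each of Theorems \ref{T:Lovelock}\emph{(a)}, \ref{T:Horndeski} and \ref{T:EsGB}, let $\gamma$ have constant negative scalar curvature. Then, for all large $t_0$, there are smooth data satisfying the constraints with $\epsilon=O(e^{-2t_0})$. Consequently, every closed $n$-manifold is the initial slice of a future complete solution.
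\end{proposition}

\begin{proof}
Consider data with $\mathring K=\kappa\mathring g$, $\mathring\phi=qt_0$ and $\mathring\pi=q$, where $\kappa$ is constant. The constraints are then $O(n)$-equivariant functions of $(\Riem(\mathring g),\kappa)$. The element $-\mathrm{Id}$ fixes these arguments, so the momentum constraint holds identically.

The Hamiltonian constraint is a smooth invariant function $\mathcal H$ that vanishes at $(0,1)$. Its differential there has the form $b_1\scal+b_2\,\delta\kappa$. We have $b_1b_2\neq0$. For Theorems \ref{T:Lovelock}(a) and \ref{T:EsGB}, this is because the differential is a nonzero multiple of the one for the Einstein equations. For Theorem \ref{T:Horndeski}, varying $\mathsf n$ in \eqref{E:SS} shows that $(b_1,b_2)$ is a nonzero multiple of $(\GT/4,3\Theta)$.

Let $\tau=e^{-t_0}$. Put $\mathring g=\tau^{-2}e^{2u}\gamma$ and $\kappa=1+\mu\tau^2$, with $\mu=-b_1\scal(\gamma)/b_2$. The map $(\tau^2,u)\mapsto\tau^{-2}\mathcal H$ extends smoothly to a neighborhood of $(0,0)$ in $\mathbb R\times H^{N+1}$, with values in $H^{N-1}$. At $\tau=0$ it equals $b_1\big(\scal(e^{2u}\gamma)-\scal(\gamma)\big)$. Its derivative in $u$ at $u=0$ is
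\[
2b_1\big(-(n-1)\Delta-\scal(\gamma)\big),
\]
which is invertible. The implicit function theorem gives a solution with $\|u\|_{N+1}=O(\tau^2)$. It is smooth by elliptic regularity, and $\epsilon=O(\tau^2)$.

Every closed manifold of dimension $n\geq3$ carries a metric of constant negative scalar curvature \cite{Au}. The last claim therefore follows from Theorem \ref{T:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} I. M. Anderson and T. Duchamp, \emph{On the existence of global variational principles}, Amer. J. Math. 102 (1980), 781--868.
\bibitem{An} M. T. Anderson, \emph{Existence and stability of even-dimensional asymptotically de Sitter spaces}, Ann. Henri Poincar\'e 6 (2005), 801--820.
\bibitem{Au} T. Aubin, \emph{M\'etriques riemanniennes et courbure}, J. Differential Geom. 4 (1970), 383--424.
\bibitem{BLL} L. Bernard, L. Lehner and R. Luna, \emph{Challenges to global solutions in Horndeski's theory}, Phys. Rev. D 100 (2019), 024011.
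\bibitem{BD} D. G. Boulware and S. Deser, \emph{String-generated gravity models}, Phys. Rev. Lett. 55 (1985), 2656--2660.
\bibitem{CP} C. Charmousis and A. Padilla, \emph{The instability of vacua in Gauss-Bonnet gravity}, JHEP 12 (2008), 038.
\bibitem{Ch} D. Christodoulou, \emph{The Action Principle and Partial Differential Equations}, Princeton University Press, 2000.
\bibitem{FRS} G. Fournodavlos, I. Rodnianski and J. Speck, \emph{Stable big bang formation for Einstein's equations: the complete sub-critical regime}, J. Amer. Math. Soc. 36 (2023), 827--916.
\bibitem{Fr} H. Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. 107 (1986), 587--609.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{Ho} G. W. Horndeski, \emph{Second-order scalar-tensor field equations in a four-dimensional space}, Int. J. Theor. Phys. 10 (1974), 363--384.
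\bibitem{KYY} T. Kobayashi, M. Yamaguchi and J. Yokoyama, \emph{Generalized G-inflation: inflation with the most general second-order field equations}, Prog. Theor. Phys. 126 (2011), 511--529; arXiv:1105.5723.
\bibitem{KR} \'A. D. Kov\'acs and H. S. Reall, \emph{Well-posed formulation of Lovelock and Horndeski theories}, Phys. Rev. D 101 (2020), 124003.
\bibitem{Le} M. Leimbacher, \emph{Stability of de Sitter space and expansion at the conformal boundary}, arXiv:2605.03481.
\bibitem{Lo} D. Lovelock, \emph{The Einstein tensor and its generalizations}, J. Math. Phys. 12 (1971), 498--501.
\bibitem{MN} P. Mart\'in-Moruno and N. J. Nunes, \emph{Attracted to de Sitter II: cosmology of the shift-symmetric Horndeski models}, arXiv:1506.02497.
\bibitem{PR} G. Papallo and H. S. Reall, \emph{On the local well-posedness of Lovelock and Horndeski theories}, Phys. Rev. D 96 (2017), 044019.
\bibitem{PSTV} E. O. Pozdeeva, M. Sami, A. V. Toporensky and S. Yu. Vernov, \emph{Stability analysis of de Sitter solutions in models with the Gauss-Bonnet term}, Phys. Rev. D 100 (2019), 083527.
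\bibitem{RTW} H. S. Reall, N. Tanahashi and B. Way, \emph{Shock formation in Lovelock theories}, Phys. Rev. D 91 (2015), 044013.
\bibitem{Ri} H. Ringstr\"om, \emph{Future stability of the Einstein-non-linear scalar field system}, Invent. Math. 173 (2008), 123--208.
\bibitem{RS} I. Rodnianski and J. Speck, \emph{The nonlinear future stability of the FLRW family of solutions to the irrotational Euler-Einstein system with a positive cosmological constant}, J. Eur. Math. Soc. 15 (2013), 2369--2462.
\bibitem{Se} R. T. Seeley, \emph{Complex powers of an elliptic operator}, Proc. Sympos. Pure Math. 10 (1967), 288--307.
\bibitem{Sp} J. Speck, \emph{The nonlinear future stability of the FLRW family of solutions to the Euler-Einstein system with a positive cosmological constant}, Selecta Math. 18 (2012), 633--715.
\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations III}, 2nd ed., Springer, 2011.
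\bibitem{Wh} J. T. Wheeler, \emph{Symmetric solutions to the maximally Gauss-Bonnet extended Einstein equations}, Nucl. Phys. B 273 (1986), 732--748.
\bibitem{Ze} R. Zegers, \emph{Birkhoff's theorem in Lovelock gravity}, J. Math. Phys. 46 (2005), 072502.
\end{thebibliography}

\end{document}
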